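\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Prob}{\mathrm{Prob}}

\title[Optimal volume growth and optimal lifting]{Optimal volume growth and optimal lifting for discrete subgroups via stationary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected real semisimple linear group whose simple factors have real rank at least two. Give its symmetric space $X$ the Finsler metric defined by the sum of the positive roots, in which a ball of radius $R$ has volume $e^{R+o(R)}$. We show that, for every discrete subgroup $\Gamma<G$, passing from an open subset of $\Gamma\backslash X$ to its $R$-neighborhood multiplies the volume by $e^{R-o(R)}$, until a definite proportion of the quotient is filled. The estimate is uniform in $\Gamma$. In particular, the volume growth entropy of $\Gamma\backslash X$ in this metric is either zero or equal to that of $X$. When $G$ is simple, we also prove Sarnak's optimal lifting property for every lattice in $G$ and all of its finite index subgroups, congruence or not.
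\par
The key ingredient is the structure theorem of Nevo--Zimmer for stationary measures. The only spectral information used is property (T).
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation and statement of the main theorems}
Let $G$ be a connected real semisimple linear group without compact factors, let $X=G/K$ be its symmetric space, and let $\Gamma<G$ be discrete. Borel \cite{Bor} proved that lattices are Zariski dense, and one would like to know which growth conditions force an arbitrary $\Gamma$ to resemble a lattice. Skenderi \cite{Sk} showed that $\Gamma$ is Zariski dense once its critical exponent is close enough to the volume growth entropy of $X$. When $G$ has property (T), the gap theorems of Corlette, Leuzinger and Quint \cite{Cor}, \cite{Leu}, \cite{Q} show that a hypothesis of this kind forces finite covolume. As is stressed in \cite{Sk}, theorems valid for all discrete subgroups are scarce. A notable one is the theorem of Fr\k{a}czyk--Gelander \cite{FG} on unbounded injectivity radius, recently made effective in \cite{GMSY}.

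The critical exponent measures the growth of the fibers of $X\to\Gamma\backslash X$. In this paper we study the growth of the base. Property (T) implies that subsets of $\Gamma\backslash X$ expand at some uniform exponential rate (see \cite{Leu}), and they cannot expand faster than balls in $X$. We show that in higher rank they always expand at the fastest possible rate.

From now on, every simple factor of $G$ has real rank at least two. Let $\kappa:G\to\mathfrak a^+$ be the Cartan projection and $2\rho$ the sum of the positive roots, counted with multiplicity. Put
\begin{align*}
|g|:=2\rho(\kappa(g)),\qquad B_R:=\{g\in G:|g|\le R\},\qquad d_\rho(gK,hK):=|g^{-1}h|.
\end{align*}
Then $d_\rho$ is an invariant metric on $X$, bi-Lipschitz to the Riemannian one, and its balls of radius $R$ have volume $e^{R+o(R)}$. For $E\subset\Gamma\backslash X$, let $E_R$ be the set of points within $d_\rho$-distance $R$ of a point of $E$.

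\begin{thm}\label{main}
For every $\epsilon>0$ there exists $c=c(G,\epsilon)>0$ so that the following holds. If $\Gamma<G$ is any discrete subgroup, $E\subset\Gamma\backslash X$ is open and $R\ge0$, then
\begin{align*}
\vol(E_R)\ge c\,\min\big\{e^{(1-\epsilon)R}\,\vol(E),\ \vol(\Gamma\backslash X)\big\}.
\end{align*}
\end{thm}

Thus a single set that expands too slowly at a single scale certifies that $\Gamma$ is a lattice, hence Zariski dense, and bounds its covolume.

\begin{cor}\label{entropy}
Let $\Gamma<G$ be discrete.
\begin{itemize}
\item[(a)] If $\Gamma$ has infinite covolume, then for every $x\in\Gamma\backslash X$ the $d_\rho$-ball of radius $R$ about $x$ has volume $e^{R+o(R)}$.
\item[(b)] If $\Gamma$ is a lattice of covolume $V$, then all nonempty open $E,E'\subset\Gamma\backslash X$ satisfy
\begin{align*}
d_\rho(E,E')\le(1+\epsilon)\log\frac{V^2}{\vol(E)\,\vol(E')}+C(G,\epsilon).
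\end{align*}
\end{itemize}
\end{cor}

In Theorem \ref{main} the direction of fastest expansion depends on $E$. Our second theorem says that, for lattices and typical starting points, each edge of the Weyl chamber is such a direction. For a simple root $\alpha$, let $H_\alpha\in\mathfrak a^+$ be the vector on which all other simple roots vanish, normalized by $2\rho(H_\alpha)=1$. Put $a^\alpha_t:=\exp(tH_\alpha)$.

\begin{thm}\label{pairs}
Suppose that $G$ is simple. For every simple root $\alpha$ and every $\epsilon>0$ there exist $C,c>0$ so that the following holds. For every lattice $\Gamma<G$, of covolume $V$, there is a number $t$ with $0\le t\le(1+\epsilon)\log(1+V)+C$ such that, for all $s\ge0$, the pairs $(y,y')\in(G/\Gamma)^2$ with
\begin{align*}
y'\notin B_s\,a^\alpha_t\,B_s\,y
\end{align*}
form a proportion at most $Ce^{-cs}$ of all pairs.
\end{thm}

These theorems have arithmetic consequences. Let $G$ be simple, and let $\|\cdot\|$ be a matrix norm in a nontrivial irreducible representation of $G$ with highest restricted weight $\chi$. The set $\{g:\|g\|\le T\}$ has volume $T^{\mathsf a+o(1)}$, where $\mathsf a:=\max_\alpha1/\chi(H_\alpha)$. Hence a lattice has at most $T^{\mathsf a+o(1)}$ elements of norm at most $T$, and the exponent in part (b) below cannot be lowered.

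\begin{cor}[Optimal lifting]\label{lifting}
Let $\Lambda<G$ be a lattice and let $\epsilon>0$. There exist $C,c>0$ so that, for every transitive action of $\Lambda$ on a finite set $\Omega$, the following hold.
\begin{itemize}
\item[(a)] For all nonempty $S,S'\subset\Omega$ there is $\gamma\in\Lambda$ with $\gamma S\cap S'\ne\emptyset$ and
$|\gamma|\le(1+\epsilon)\log\frac{(\#\Omega)^2}{\#S\,\#S'}+C$.
\item[(b)] Suppose that $G$ is simple and that a norm $\|\cdot\|$ as above has been fixed. For all but a proportion $C(\#\Omega)^{-c}$ of the pairs $(x,x')\in\Omega^2$, there is $\gamma\in\Lambda$ with $\gamma x=x'$ and $\|\gamma\|\le(\#\Omega)^{1/\mathsf a+\epsilon}$.
\end{itemize}
\end{cor}

For instance, if $n\ge2$, then almost every element of $\mathrm{Sp}_{2n}(\mathbb Z/q\mathbb Z)$ lifts to an integral symplectic matrix with entries at most $q^{(2n+1)/(n+1)+\epsilon}$. We make some comments on these statements.

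\begin{rem}
Sarnak \cite{Sar} proved the optimal lifting property for $\mathrm{SL}_2(\mathbb Z)\to\mathrm{SL}_2(\mathbb Z/q\mathbb Z)$. Golubev--Kamber \cite{GK} studied it for general families of lattices and deduced it from Sarnak's density conjecture for automorphic forms. It is known for the action of $\mathrm{SL}_3(\mathbb Z)$ on projective planes over prime fields, by Kamber--Lavner \cite{KL}, and for the principal congruence subgroups of $\mathrm{SL}_n(\mathbb Z)$, by Assing--Blomer, Jana--Kamber and Assing--Blomer--Nelson \cite{AB}, \cite{JK}, \cite{ABN}. Corollary \ref{lifting} applies to all lattices in simple groups of higher rank, including the cocompact ones whose finite quotients are not known, and uses no density estimate.
\end{rem}

\begin{rem}
The usual spectral argument bounds expansion from below in terms of the norm of an averaging operator on $L^2_0(G/\Gamma)$. It gives Theorem \ref{main} when this representation is tempered. Temperedness fails in general, even for Zariski dense subgroups of infinite covolume \cite{FO}.
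\end{rem}

\begin{rem}
Theorem \ref{main} is false for every simple group of real rank one, including those with property (T). Indeed, a torsion-free cocompact lattice has nontrivial normal subgroups of infinite index \cite{Del}, and the corresponding covers have strictly smaller entropy than $X$ \cite{Sam}. We do not know whether Theorem \ref{pairs} holds with $H_\alpha$ replaced by a regular direction.
\end{rem}

\subsection{Brief sketch of the proof}
Suppose that $E$ expands slowly. Move a random point of $E$ along a long random geodesic of singular type $\alpha$. Since the possible endpoints occupy little volume, the endpoint often fails to determine the direction from which it was reached. This direction is a point of a flag variety $\F_\alpha$. The main observation is that the ambiguity survives arbitrarily long travel along geodesics of any other singular type. So, treating the simple roots one after another, we obtain a random point whose direction of arrival is ambiguous in all the $\F_\alpha$ at once.

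If the lengths of the geodesics are chosen at random, the conditional law of the direction of arrival is distributed according to an almost stationary measure. By Nevo--Zimmer \cite{NZ}, each ergodic component of a limiting stationary measure either is invariant or has some $\F_\alpha$ as a factor. The second alternative would remove the ambiguity. The first, by property (T), forces the random point to fill a definite proportion of the quotient.

The idea of applying \cite{NZ} to limits of random walks on $G/\Gamma$ is due to Fr\k{a}czyk--Gelander \cite{FG}; see also \cite{GMSY}. There it is applied to stabilizers, whereas we apply it to Radon--Nikodym derivatives. Transport along walls is in the spirit of the high entropy method of Einsiedler--Katok \cite{EK}, which Fr\k{a}czyk--Lee \cite{FL} applied to groups of infinite covolume.

\subsection{Organization of the paper}
In section \ref{prelim} we fix notation and prove three lemmas about flag varieties. In section \ref{NZsection} we recall the theorem of Nevo--Zimmer and derive the consequence we need. In section \ref{mainsection} we prove Theorem \ref{main}, and in section \ref{liftsection} we prove Theorem \ref{pairs} and Corollary \ref{lifting}.

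\section{Semisimple Lie groups and their flag varieties}\label{prelim}
\subsection{Basic structure theory}
Fix an Iwasawa decomposition $G=KAN$, the minimal parabolic subgroup $P\supset AN$, and the set $\Delta=\{\alpha_1,\dots,\alpha_\ell\}$ of simple restricted roots. Let $\eta_K$ be the Haar probability measure of $K$. The function $|\cdot|$ is bi-$K$-invariant, symmetric and subadditive, and $|a^\alpha_t|=t$ for $t\ge0$.

Let $Q_\alpha\supset P$ be the maximal parabolic subgroup whose Lie algebra is the sum of the nonnegative eigenspaces of $\mathrm{ad}\,H_\alpha$. Let $U_\alpha$ be its unipotent radical and $\bar U_\alpha$ the opposite unipotent group. The group $K_\alpha:=K\cap Q_\alpha$ commutes with $a_t^\alpha$ and normalizes $\bar U_\alpha$, and $Q_\alpha=K_\alpha AN$. For $t>0$, conjugation by $a^\alpha_t$ contracts $\bar U_\alpha$ and multiplies its Haar measure by $e^{-t}$.

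Put $\F:=G/P$ and $\F_\alpha:=G/Q_\alpha$. Let $\pi_\alpha:\F\to\F_\alpha$ be the projection and $o_\alpha:=eQ_\alpha$. Let $\nu$ be the $K$-invariant probability measure on $\F$. The function $J_g:=d(g_*\nu)/d\nu$ is continuous, positive and at most $e^{|g|}$. For $\nu$-almost every $\zeta$, the limit
\begin{align}\label{limit}
\zeta_\infty:=\lim_{t\to\infty}a^\alpha_t\zeta\ \in\ Q_\alpha/P=\pi_\alpha^{-1}(o_\alpha)
\end{align}
exists, and its law is the $K_\alpha$-invariant measure on the connected manifold $Q_\alpha/P$.

By a theorem of Tits (see Chapter 6 of \cite{BQ}), $G$ has an irreducible representation $W_\alpha$ whose highest restricted weight space, of weight $\chi_\alpha$, is a line $\mathbb Rv_\alpha$ with stabilizer $Q_\alpha$. We give $W_\alpha$ a $K$-invariant inner product for which $\mathfrak a$ acts by symmetric operators. We give $\F_\alpha\subset\mathbb P(W_\alpha)$ the metric $d([v],[v'])=\|v\wedge v'\|/(\|v\|\,\|v'\|)$.

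\subsection{Some ingredients from the theory of unitary representations}
The group $G$ has property (T). We use this in the following form; see \cite{BHV}.

\begin{fact}\label{T}
Let $\lambda$ be a symmetric absolutely continuous probability measure on $G$ whose support is a neighborhood of $e$. There is $\vartheta<1$ so that $\|\pi(\lambda)\|\le\vartheta$ for every unitary representation $\pi$ without nonzero invariant vectors.
\end{fact}

Let $G$ act ergodically on a probability space, preserving the measure $\mu$, and suppose that $B_sE\cap E'=\emptyset$. If $\lambda$ is the uniform measure on $B_1$ and $n\le s$, then $\langle\pi(\lambda)^n1_E,1_{E'}\rangle=0$. Fact \ref{T} therefore gives constants $C,c>0$, depending only on $G$, with
\begin{align}\label{concentration}
\mu(E)\,\mu(E')\le Ce^{-cs}.
\end{align}
The same holds for $G\times G$, with $B_s\times B_s$ in place of $B_s$.

\subsection{Random singular geodesics}
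Let $\sigma$ be the probability measure on $G$ with density proportional to $e^{-2|g|}$. It is symmetric and bi-$K$-invariant. Let $\tau_{\alpha,L}$ be the law of $ka^\alpha_tg$, where $k\sim\eta_K$, $t$ is uniform in $[0,L]$, $g\sim\sigma$, and the three are independent. This measure is bi-$K$-invariant. Recall that bi-$K$-invariant measures commute under convolution.

\begin{defn}
A probability measure on $G$ is \emph{$L$-spread} if it equals $\tau'*\tau_{\alpha_1,L_1}*\dots*\tau_{\alpha_\ell,L_\ell}$, where $\tau'$ is bi-$K$-invariant and $L_j\ge L$ for all $j$.
\end{defn}

The first lemma is a form of the amenability of $P$. Norms of measures are total variation norms.

\begin{lem}\label{spread}
For all $g\in G$ and $\epsilon>0$ there exists $L$ so that the following holds. Let $\mu$ be a $K$-invariant probability measure on a Borel $G$-space $Z$, and let $\tau$ be $L$-spread. Then the measure $\Theta:=\tau*(\mu\otimes\nu)$ on $Z\times\F$, with the diagonal action, satisfies
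$\|g_*\Theta-J_g\Theta\|\le\epsilon$.
\end{lem}
\begin{proof}
For a bi-$K$-invariant $\tau$, let $\hat\tau$ be the probability measure on $AN$ with $\tau=\eta_K*\hat\tau$. Since $\tau*\tau'=\tau*\eta_K*\hat\tau'=\eta_K*\hat\tau*\hat\tau'$, the map $\tau\mapsto\hat\tau$ respects convolution. We claim that
\begin{align}\label{reiter}
\|\delta_p*\hat\tau-\hat\tau\|\longrightarrow0\quad\text{as }L\to\infty,
\end{align}
uniformly for $L$-spread $\tau$ and for $p$ in compact subsets of $AN$. The groups $a^\alpha_{\mathbb R}U_\alpha$ generate $AN$, and the factors of $\hat\tau$ commute. So it suffices to treat $\tau=\tau_{\alpha,L}$ and $p\in a^\alpha_{\mathbb R}U_\alpha$. Write $a_t=a^\alpha_t$.

An element $h\sim\sigma$ is almost surely of the form $k_0\bar up_0$ with $k_0\in K_\alpha$, $\bar u\in\bar U_\alpha$ and $p_0\in AN$, and the law of $(\bar u,p_0)$ is absolutely continuous. Let $\omega$ be the law of $p_0$. Let $p_t$ be the $AN$-component of $a_t\bar ua_{-t}$, so that $p_t\to e$ as $t\to\infty$. The $AN$-component of $a_th$ is $a_t(a_{-t}p_ta_t)p_0$, and $a_{-t}p_ta_t\to e$ because $a_{-t}$ does not expand $AN$. Conditioning on $\bar u$ and using continuity of translation in $L^1$, we obtain
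\begin{align*}
\Big\|\hat\tau_{\alpha,L}-\frac1L\int_0^L\delta_{a_t}*\omega\,dt\Big\|\longrightarrow0.
\end{align*}
The average on the right is asymptotically invariant under $a_{\mathbb R}$. It is also asymptotically invariant under $u\in U_\alpha$, since $ua_t=a_t(a_{-t}ua_t)$ and $a_{-t}ua_t\to e$. This proves (\ref{reiter}).

As $\mu$ is $K$-invariant, $\Theta$ is the law of $(kpz,kP)$ for independent $k\sim\eta_K$, $p\sim\hat\tau$ and $z\sim\mu$. Write $gk=k'p'$ with $k'\in K$ and $p'\in AN$. Then $|p'|=|g|$, and $k'$ has law $J_g(k'P)\,d\eta_K(k')$. The measure $g_*\Theta$ is the law of $(k'p'pz,k'P)$. By (\ref{reiter}) it is close to the law of $(k'pz,k'P)$, which is $J_g\Theta$.
\end{proof}

The next lemma says that geodesics of type $\beta$ do not bring points of $\F_\alpha$ together when $\beta\ne\alpha$. It is essential that $r'$ does not depend on $L$.

\begin{lem}\label{transport}
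For all $r,\epsilon>0$ there exists $r'>0$ so that, if $\alpha\neq\beta$, $L>0$, and $\zeta,\zeta'\in\F_\alpha$ satisfy $d(\zeta,\zeta')\ge r$, then
$\tau_{\beta,L}\{w:d(w\zeta,w\zeta')<r'\}\le\epsilon$.
\end{lem}
\begin{proof}
We may write $w=k_1a^\beta_tkg$ with $k\sim\eta_K$ independent of $t$ and $g$. The element $k_1$ is an isometry, and the law of $g$ is tight. So it suffices to prove the statement for $a^\beta_tk$, uniformly in $t\ge0$.

Let $W^+\subset W_\alpha$ be the top eigenspace of $H_\beta$, and let $\Pi$ be the orthogonal projection onto it. For unit vectors $v,v'$ representing $\zeta,\zeta'$, we have
\begin{align*}
d(a^\beta_tk\zeta,\,a^\beta_tk\zeta')\ge\|\Pi kv\wedge\Pi kv'\|\qquad(t\ge0).
\end{align*}
The square of the right side is an analytic function on the connected group $K$. We show that it is not identically zero when $\zeta\ne\zeta'$. Its zero set is then null, and the lemma follows by compactness of $\{(\zeta,\zeta'):d(\zeta,\zeta')\ge r\}$.

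Suppose that it vanishes identically. We may assume $v=v_\alpha$. The kernel of $\wedge^2\Pi$ is invariant under the parabolic subgroup $\bar Q_\beta$ opposite to $Q_\beta$, and $G=\bar Q_\beta K$. So this kernel contains the $G$-submodule $\mathcal W\subset\wedge^2W_\alpha$ generated by $v_\alpha\wedge v'$.

The space $\{u:v_\alpha\wedge u\in\mathcal W\}$ is $P$-invariant and strictly contains $\mathbb Rv_\alpha$. It therefore contains a weight vector $u\notin\mathbb Rv_\alpha$ with $\mathfrak nu\subset\mathbb Rv_\alpha$. Since $u$ is not a highest weight vector, some simple root space $\mathfrak g_{\alpha'}$ does not kill it, so $u$ has weight $\chi_\alpha-\alpha'$. This weight space equals $\mathfrak g_{-\alpha'}v_\alpha$, which is zero unless $\alpha'=\alpha$. As $\alpha(H_\beta)=0$, we get $u\in W^+$. Thus $v_\alpha\wedge u\in\mathcal W$ is not killed by $\wedge^2\Pi$, a contradiction.
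\end{proof}

The last lemma is needed only for Theorem \ref{pairs}.

\begin{lem}\label{separation}
Suppose that $G$ is simple, and fix $\alpha$. For all $r,\epsilon>0$ there exist $r',t_1>0$ so that the following holds. If $t\ge t_1$ and $k,k'\in K$ satisfy $d(ko_\alpha,k'o_\alpha)\ge r$, then there is $S\subset\F$ with $\nu(S)\ge1-\epsilon$ such that
\begin{align*}
d\big(\pi_\beta(ka^\alpha_t\zeta),\,\pi_\beta(k'a^\alpha_t\zeta')\big)\ge r'\qquad\text{for all }\zeta,\zeta'\in S\text{ and all }\beta\in\Delta.
\end{align*}
\end{lem}
\begin{proof}
It suffices to treat one $\beta$. The top eigenspace $W^+\subset W_\beta$ of $H_\alpha$ is spanned by the lines in $\pi_\beta(Q_\alpha/P)$. It is a proper subspace because $G$ is simple. Its stabilizer contains the maximal subgroup $Q_\alpha$, so equals $Q_\alpha$. Hence $kW^+\ne k'W^+$, and
\begin{align*}
\{\zeta\in Q_\alpha/P:k\pi_\beta(\zeta)\in\mathbb P(k'W^+)\}
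\end{align*}
is a proper analytic subset of $Q_\alpha/P$, hence null. By compactness there is $r'>0$, independent of $k$ and $k'$, so that the limit (\ref{limit}) satisfies $d(k\pi_\beta(\zeta_\infty),\mathbb P(k'W^+))\ge3r'$ outside a set of $\nu$-measure $\epsilon/2$. For $t$ large, $d(\pi_\beta(a_t^\alpha\zeta),\pi_\beta(\zeta_\infty))\le r'$ outside another set of measure $\epsilon/2$. Let $S$ be the complement of these two sets, and note that $k'\pi_\beta(\zeta'_\infty)\in\mathbb P(k'W^+)$.
\end{proof}

\section{Background on the work of Nevo--Zimmer, and a consequence}\label{NZsection}
A probability measure $\mathbf P$ on a $G$-space is \emph{$\sigma$-stationary} if $\sigma*\mathbf P=\mathbf P$. The next theorem is where the assumption on the ranks is really used.

\begin{thm}[Nevo--Zimmer, Theorem 1 of \cite{NZ}]\label{NZ}
Let $\mathbf P$ be an ergodic $\sigma$-stationary probability measure on a compact metrizable $G$-space $Y$. Then either $\mathbf P$ is $G$-invariant, or there are a proper parabolic subgroup $Q<G$ and a measurable equivariant map $(Y,\mathbf P)\to G/Q$.
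\end{thm}

We also use two classical facts of Furstenberg \cite{Fur}. The only $\sigma$-stationary probability measure on $\F_\alpha$ is $\pi_{\alpha*}\nu$, and for independent $g_i\sim\sigma$ the measures $(g_1\cdots g_n)_*\pi_{\alpha*}\nu$ converge almost surely to a Dirac mass. It follows that every $\sigma$-stationary probability measure on $\F_\alpha\times\F_\alpha$ is supported on the diagonal. Indeed, such a measure is the expectation of its random translates, and these converge to a Dirac mass on the diagonal.

The following proposition is the form in which we apply Theorem \ref{NZ}.

\begin{prop}\label{collapse}
For all $c,r>0$ there exist $L_0,\delta>0$ so that the following holds. Let $G$ act on a standard $\sigma$-finite measure space $(Z,m)$, preserving $m$. Let $\mu$ be a $K$-invariant probability measure on $Z$, let $\tau$ be $L_0$-spread, and assume that $\tau*\mu=f\,m$. Suppose that there are random variables $y$, $\xi$ and $(\xi^\alpha)_{\alpha\in\Delta}$ such that
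\begin{itemize}
\item[(i)] the pair $(y,\xi)$ and each pair $(y,\xi^\alpha)$ have law $\Theta:=\tau*(\mu\otimes\nu)$;
\item[(ii)] with probability at least $c$, we have $d(\pi_\alpha\xi,\pi_\alpha\xi^\alpha)\ge r$ for all $\alpha\in\Delta$.
\end{itemize}
Then the projection of $\sqrt f$ onto the $G$-invariant vectors in $L^2(Z,m)$ has norm at least $\delta$.
\end{prop}
\begin{proof}
Suppose not. Take a sequence of such data for which $L_0\to\infty$ and the norm of the projection tends to $0$. We suppress the index of the sequence.

\textbf{Step 1: a stationary limit.} Let $\theta_y\in Y:=\Prob(\F)$ be the conditional law of $\xi$ given $y$. For $\theta\in Y$ put
\begin{align*}
u_g(\theta):=\int J_g\,d\theta,\qquad g^{-1}\cdot\theta:=\frac{(g^{-1})_*(J_g\theta)}{u_g(\theta)}.
\end{align*}
The identity $J_{gh}(\xi)=J_g(\xi)J_h(g^{-1}\xi)$ shows that this defines a continuous action of $G$ on the compact space $Y$. Disintegrating the conclusion of Lemma \ref{spread} over $Z$, we find that for each $g$,
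\begin{align*}
\int_Z\big\|f(g^{-1}y)\,\theta_{g^{-1}y}-f(y)\,u_g(\theta_y)\,(g^{-1}\cdot\theta_y)\big\|\,dm(y)\longrightarrow0.
\end{align*}
In particular,
\begin{align}\label{RN}
\int_Z\big|f(g^{-1}y)-f(y)\,u_g(\theta_y)\big|\,dm(y)\longrightarrow0,
\end{align}
and $\|\theta_{g^{-1}y}-g^{-1}\cdot\theta_y\|\to0$ in probability.

Pass to a subsequence along which the joint law of $(\theta_y,\xi,(\xi^\alpha))$ converges. Denote the limiting random variables by $(\theta,\xi,(\xi^\alpha))$, and the law of $\theta$ by $\mathbf P$. For $\phi\in C(Y)$, the invariance of $m$ gives
\begin{align*}
\int\phi(\theta_y)f(y)\,dm=\int\phi(\theta_{g^{-1}y})f(g^{-1}y)\,dm=\int\phi(g^{-1}\cdot\theta_y)\,u_g(\theta_y)f(y)\,dm+o(1).
\end{align*}
Hence $g_*\mathbf P=u_g\mathbf P$ for all $g$. Since $\sigma*\nu=\nu$, we have $\int J_g\,d\sigma(g)=1$, so $\mathbf P$ is $\sigma$-stationary. Almost every ergodic component $\mathbf P'$ of $\mathbf P$ also satisfies $g_*\mathbf P'=u_g\mathbf P'$ (see \cite{GS}), and so is $\sigma$-stationary.

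\textbf{Step 2: the components.} If $\mathbf P'$ is invariant, then it is carried by
\begin{align*}
Y_0:=\{\theta:u_g(\theta)=1\text{ for all }g\in G\}.
\end{align*}
Otherwise Theorem \ref{NZ} provides a simple root $\alpha$ and an equivariant map $\Phi:(Y,\mathbf P')\to\F_\alpha$. Consider the measure $\int\delta_\theta\otimes\theta\,d\mathbf P'(\theta)$ on $Y\times\F$. Its translate by $g$ is $\int\delta_\theta\otimes J_g\theta\,d\mathbf P'(\theta)$, so it is $\sigma$-stationary. Its image under $\Phi\times\pi_\alpha$ is therefore supported on the diagonal of $\F_\alpha\times\F_\alpha$. This means that $\pi_{\alpha*}\theta=\delta_{\Phi(\theta)}$ almost surely. We conclude that, for $\mathbf P$-almost every $\theta\notin Y_0$, the measure $\pi_{\alpha*}\theta$ is a Dirac mass for some $\alpha$.

By (i), we have $\mathbb E[\phi(\theta_y)\psi(\xi^\alpha)]=\mathbb E[\phi(\theta_y)\int\psi\,d\theta_y]$ for continuous $\phi$ and $\psi$, and likewise for $\xi$. These identities pass to the limit. So, in the limit, $\xi$ and each $\xi^\alpha$ have conditional law $\theta$ given $\theta$. The event in (ii) is closed, so it has probability at least $c$ in the limit. Almost surely on this event, no $\pi_{\alpha*}\theta$ is a Dirac mass. Therefore $\mathbf P(Y_0)\ge c$.

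\textbf{Step 3: property (T).} By (\ref{RN}) and the Cauchy--Schwarz inequality, for every $g\in G$,
\begin{align*}
\big\langle g\sqrt f,\sqrt f\big\rangle\longrightarrow\int\sqrt{u_g}\,d\mathbf P\ \ge\ c.
\end{align*}
Integrate against $\sigma^{*n}$, using bounded convergence. The invariant part of $\sqrt f$ tends to zero, so Fact \ref{T} gives $c\le\vartheta^n$ for every $n$. This is a contradiction.
\end{proof}

\section{Establishing the main theorem}\label{mainsection}
Let $Z:=G/\Gamma$, with its invariant measure $m$. We identify $\Gamma\backslash X$ with $K\backslash Z$. Open subsets $E$ of $\Gamma\backslash X$ then correspond to $K$-invariant open subsets of $Z$, the volume corresponds to $m$, and $E_R$ corresponds to $B_RE$.

If $\mu$ is a probability measure on $Z$, then $\sigma*\mu$ has a positive continuous $K$-invariant density $f$, which satisfies
\begin{align}\label{harnack}
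f(gz)\le e^{2|g|}f(z)\qquad(g\in G,\ z\in Z).
\end{align}
Fix $\alpha$, write $a_t=a^\alpha_t$, and put
\begin{align*}
f_t(y):=\int_Kf(a_{-t}k^{-1}y)\,dk.
\end{align*}
This is the density of $y=ka_tz$, for independent $k\sim\eta_K$ and $z\sim f\,m$. Since bi-$K$-invariant measures commute, $f_t$ also satisfies (\ref{harnack}). The conditional law of $k$ given $y$ has density $k\mapsto f(a_{-t}k^{-1}y)/f_t(y)$.

\begin{defn}
The pair $(z,t)$ is \emph{$r$-branching} (for $f$ and $\alpha$) if
\begin{align*}
\int_{\{k\,:\,d(ko_\alpha,o_\alpha)\ge r\}}f(a_{-t}k^{-1}a_tz)\,dk\ \ge\ \tfrac12f_t(a_tz).
\end{align*}
\end{defn}

Suppose that $(z,t)$ is $r$-branching and $y=ka_tz$. If $k'$ is sampled from the conditional law of $k$ given $y$, then $d(ko_\alpha,k'o_\alpha)\ge r$ with probability at least $1/2$. The next lemma says that slow spreading forces frequent branching.

\begin{lem}\label{branching}
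For every $\epsilon\in(0,1)$ there exist $r,c_0,L_*>0$, depending only on $G$ and $\epsilon$, so that the following holds. If $L\ge L_*$ and $f_L(a_Lz)\ge e^{-(1-\epsilon)L}f(z)$, then the set of $t\in[0,L]$ for which $(z,t)$ is $r$-branching has measure at least $c_0L$.
\end{lem}
\begin{proof}
Put $\varphi(t):=\log f_t(a_tz)$. By (\ref{harnack}) for $f$ and for $f_t$, the function $\varphi$ is $4$-Lipschitz. Also $\varphi(0)=\log f(z)$.

Let $\mathcal O\subset\bar U_\alpha$ be the exponential of the open unit ball. For $\bar u\in\mathcal O$ write $\bar u=kp$ with $k\in K$ and $p\in AN$. Then $ko_\alpha=\bar uo_\alpha$ and
\begin{align*}
a_{-t}k^{-1}=(a_{-t}pa_t)\,a_{-t}\bar u^{-1},
\end{align*}
where $a_{-t}pa_t$ is bounded uniformly in $t\ge0$. The function $k\mapsto f(a_{-t}k^{-1}y)$ depends only on $ko_\alpha$. On $\mathcal Oo_\alpha$, the $K$-invariant measure is comparable to the Haar measure of $\bar U_\alpha$. So (\ref{harnack}) gives, for all open $\mathcal O'\subset\mathcal O$,
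\begin{align*}
\int_{\{k\,:\,ko_\alpha\in\mathcal O'o_\alpha\}}f(a_{-t}k^{-1}y)\,dk\ \asymp\ \int_{\mathcal O'}f(a_{-t}\bar u^{-1}y)\,d\bar u,
\end{align*}
with implied constants depending only on $G$.

Let $D>0$, take $\mathcal O'=a_D\mathcal Oa_{-D}$, and choose $r=r(D)$ so that $\mathcal O'o_\alpha$ contains the ball of radius $r$ about $o_\alpha$. For $t\ge D$,
\begin{align*}
\int_{\mathcal O'}f(a_{-t}\bar u^{-1}a_tz)\,d\bar u=e^{-D}\int_{\mathcal O}f(a_{-(t-D)}\bar u^{-1}a_{t-D}z)\,d\bar u.
\end{align*}
If $(z,t)$ is not $r$-branching, it follows that $f_t(a_tz)\le Ce^{-D}f_{t-D}(a_{t-D}z)$ with $C=C(G)$. Fix $D$ so large that $\log C\le\epsilon D/2$. Then
\begin{align*}
\varphi(t)-\varphi(t-D)\le-(1-\epsilon/2)D
\end{align*}
at all non-branching times $t\ge D$, while $\varphi(t)-\varphi(t-D)\le4D$ at all times $t\ge D$.

Let $b$ be the measure of the set of branching times in $[0,L]$. Integrating over $t\in[D,L]$ and using the Lipschitz bound at the two ends, we get
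\begin{align*}
D\big(\varphi(L)-\varphi(0)\big)-4D^2\le-(1-\epsilon/2)D(L-D)+5Db.
\end{align*}
By hypothesis $\varphi(L)-\varphi(0)\ge-(1-\epsilon)L$, so $5b\ge\epsilon L/2-5D$. The lemma holds with $c_0=\epsilon/20$ and $L_*=20D/\epsilon$.
\end{proof}

The following proposition is the heart of the proof.

\begin{prop}\label{core}
For every $\epsilon\in(0,1/2)$ there exist $R_0\ge1$ and $\delta_0>0$, depending only on $G$ and $\epsilon$, so that the following holds. Let $E\subset Z$ be open and $K$-invariant, with $0<m(E)<\infty$. If
\begin{align}\label{slow}
m(B_RE)\le e^{(1-2\epsilon)R}\,m(E)\qquad\text{for all }R\in[1,R_0],
\end{align}
then $m(B_{R_0}E)\ge\delta_0\,m(Z)$. In particular, $m(Z)<\infty$.
\end{prop}
\begin{proof}
Rescale $m$ so that $m(E)=1$. We will choose lengths $L_1,\dots,L_\ell$ in this order, and then $R_0$. All choices will be independent of $\Gamma$ and $E$.

Let $y_0$ be uniform in $E$, let $\xi_0\sim\nu$, and let $w_j=k_ja^{\alpha_j}_{t_j}g_j\sim\tau_{\alpha_j,L_j}$ for $1\le j\le\ell$, all independent. Define
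\begin{align*}
z_j:=g_jy_{j-1},\qquad y_j:=w_jy_{j-1},\qquad \xi_j:=w_j\xi_{j-1}.
\end{align*}
The density $f^j$ of $z_j$ is of the form considered above, and $f^j\le1$. Take $r,c_0,L_*$ from Lemma \ref{branching}. Let $\mathcal B_j$ be the event that $(z_j,t_j)$ is $r$-branching for $f^j$ and $\alpha_j$.

\textbf{Step 1: branching occurs at every stage.} Let $\eta>0$. Choose $R'$, depending on $\eta$ and $L_1,\dots,L_{j-1}$, so that $z_j\in B_{R'}E$ with probability at least $1-\eta/2$. The point $k_ja^{\alpha_j}_{L_j}z_j$ has the $K$-invariant density $f^j_{L_j}$, and with this probability it lies in $B_{L_j+R'}E$. If $R_0\ge L_j+R'$, then (\ref{slow}) gives
\begin{align*}
\Pr\Big(f^j_{L_j}(a^{\alpha_j}_{L_j}z_j)<e^{-(1-\epsilon)L_j}\Big)\le\frac\eta2+e^{-(1-\epsilon)L_j}\,e^{(1-2\epsilon)(L_j+R')}.
\end{align*}
This is at most $\eta$ once $L_j$ is large enough. Since $f^j\le1$, the point $z_j$ then satisfies the hypothesis of Lemma \ref{branching} with probability at least $1-\eta$. The time $t_j$ is independent of $z_j$ and of the earlier stages, so
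\begin{align*}
\Pr(\mathcal B_1\cap\dots\cap\mathcal B_j)\ge c_0\big(\Pr(\mathcal B_1\cap\dots\cap\mathcal B_{j-1})-\eta\big).
\end{align*}
Taking $\eta=\frac12(c_0/2)^\ell$, we obtain $\Pr(\mathcal B_1\cap\dots\cap\mathcal B_\ell)\ge(c_0/2)^\ell$.

\textbf{Step 2: resampling.} Given all the variables so far, and independently for different $j$, sample $(k_j',\xi_j')$ from the conditional law of $(k_j,\xi_j)$ given $(y_j,t_j)$. Then $(y_j,k'_j,\xi'_j)$ has the same law as $(y_j,k_j,\xi_j)$, and $(y_j,\xi_j,\xi'_j)$ is independent of $w_{j+1},\dots,w_\ell$. By Step 1 and the meaning of branching, with probability at least $c_1:=(c_0/4)^\ell$ we have
\begin{align*}
d(k_jo_{\alpha_j},k'_jo_{\alpha_j})\ge r\qquad\text{for all }j.
\end{align*}
The flag $g_j\xi_{j-1}$ has law $\nu$ and is independent of $t_j$. By (\ref{limit}), $d(\pi_{\alpha_j}\xi_j,k_jo_{\alpha_j})\to0$ in probability as $L_j\to\infty$, at a rate depending only on $G$. The same is true of $(k'_j,\xi'_j)$. So, if the $L_j$ are large, then with probability at least $c_1/2$,
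\begin{align*}
d(\pi_{\alpha_j}\xi_j,\pi_{\alpha_j}\xi'_j)\ge r/2\qquad\text{for all }j.
\end{align*}

\textbf{Step 3: transport.} Put $y:=y_\ell$, $\xi:=\xi_\ell$ and $\xi^{\alpha_j}:=w_\ell\cdots w_{j+1}\xi'_j$. These variables satisfy condition (i) of Proposition \ref{collapse}, where $\mu$ is the law of $y_0$ and $\tau$ is the law of $w_\ell\cdots w_1$. Each of the steps $w_{j+1},\dots,w_\ell$ has a type different from $\alpha_j$. Applying Lemma \ref{transport} to them in turn, we find $r'>0$, depending only on $r$ and $c_1$, so that with probability at least $c_1/4$,
\begin{align*}
d(\pi_{\alpha}\xi,\pi_{\alpha}\xi^{\alpha})\ge r'\qquad\text{for all }\alpha\in\Delta.
\end{align*}
Let $L_0$ and $\delta$ be given by Proposition \ref{collapse} for the constants $c_1/4$ and $r'$. They do not depend on the $L_j$, so we may require in addition that all $L_j\ge L_0$.

\textbf{Step 4: conclusion.} Let $f$ be the density of $y$. The invariant vectors in $L^2(Z)$ are constant. So Proposition \ref{collapse} shows that $m(Z)<\infty$ and $\int\sqrt f\,dm\ge\delta\sqrt{m(Z)}$. Take $R_0$ large enough for Step 1, and so large that $y\in B_{R_0}E$ with probability at least $1-\delta^2/4$. Applying the Cauchy--Schwarz inequality on $B_{R_0}E$ and on its complement gives
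\begin{align*}
\delta\sqrt{m(Z)}\le\sqrt{m(B_{R_0}E)}+\tfrac\delta2\sqrt{m(Z)}.
\end{align*}
The proposition follows with $\delta_0=\delta^2/4$.
\end{proof}

We can now prove our main result, which we restate in the notation of this section.

\begin{thm}[Theorem \ref{main}]
For every $\epsilon>0$ there exists $c=c(G,\epsilon)>0$ so that, for every discrete $\Gamma<G$, every $K$-invariant open $E\subset Z=G/\Gamma$ and every $R\ge0$,
\begin{align*}
m(B_RE)\ge c\,\min\big\{e^{(1-\epsilon)R}\,m(E),\ m(Z)\big\}.
\end{align*}
\end{thm}
\begin{proof}
We may assume that $\epsilon<1$ and $0<m(E)\le m(B_RE)<\infty$. Take $R_0$ and $\delta_0$ from Proposition \ref{core} applied with $\epsilon/2$. We construct numbers $s_i\le R$ and $K$-invariant open sets $E^i\subset B_{s_i}E$ with $m(E^i)\ge e^{(1-\epsilon)s_i}m(E)$, starting from $s_0=0$ and $E^0=E$.

Suppose that $s_i\le R-R_0$. If $m(B_{R_0}E^i)\ge\delta_0m(Z)$, then $m(B_RE)\ge\delta_0m(Z)$ and we are done. Otherwise there is $s\in[1,R_0]$ with $m(B_sE^i)>e^{(1-\epsilon)s}m(E^i)$, and we put $E^{i+1}:=B_sE^i$ and $s_{i+1}:=s_i+s$. If the first case never occurs, we reach an index with $s_i>R-R_0$, and then $m(B_RE)\ge e^{-R_0}e^{(1-\epsilon)R}m(E)$.
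\end{proof}

\begin{proof}[Proof of Corollary \ref{entropy}]
For (a), apply Theorem \ref{main} to the open unit ball about $x$. The upper bound holds because it holds in $X$. For (b), Theorem \ref{main} gives $\vol(E_R)\ge cV$ for $R=(1-\epsilon)^{-1}\log(V/\vol(E))$, and similarly for $E'$. By (\ref{concentration}), two sets of volume at least $cV$ are at bounded distance from each other. Now rename $\epsilon$.
\end{proof}

\begin{rem}
Theorem \ref{main} also gives a sharp gap in the Riemannian metric. Put $h_*:=\min_\alpha1/\|H_\alpha\|$. The $H_\alpha$ span the cone $\mathfrak a^+$, so a Riemannian ball of radius $R$ contains the $d_\rho$-ball of radius $h_*R$. Hence the Riemannian volume growth entropy of $\Gamma\backslash X$ is at least $h_*$ whenever $\Gamma$ has infinite covolume. If $G$ is a Chevalley group and $\alpha$ realizes the minimum, then equality holds for $\Gamma=Q_\alpha(\mathbb Z)$. Indeed, the Busemann function associated with $H_\alpha$ descends to $\Gamma\backslash X$, the points where it takes the value $t\|H_\alpha\|$ are at distance at least $|t|\,\|H_\alpha\|$ from the basepoint, and the volume pushes forward to a multiple of $e^t\,dt$.
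\end{rem}

\section{Establishing optimal lifting}\label{liftsection}
We use the following uniform version of the Kazhdan--Margulis theorem.

\begin{fact}[Gelander--Levit--Margulis, Theorem 1.2 of \cite{GLM}]\label{KM}
There is a neighborhood of $e$ in $G$ which, for every lattice $\Gamma<G$, meets trivially the stabilizers of at least half of the points of $G/\Gamma$.
\end{fact}

For a typical starting point, one stage of branching will suffice. The reason is that we may prepend a path of bounded length, which converts an ambiguity in $\F_\alpha$ into an ambiguity in every $\F_\beta$.

\begin{proof}[Proof of Theorem \ref{pairs}]
Write $a_t=a_t^\alpha$ and $Z=G/\Gamma$, so that $m(Z)=V$. We may assume $\epsilon<1/2$. All constants depend only on $G$ and $\epsilon$.

\textbf{Step 1: a branching time.} Let $y_1$ be uniform in $Z$, and let $f$ be the density of $\sigma*\delta_{y_1}$. The value $f(z)$ is the sum of the density of $\sigma$ over $\{g:gy_1=z\}$. By Fact \ref{KM}, there is a constant $C_1$ so that $f\le C_1$ with probability at least $1/2$.

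Let $g\sim\sigma$ and $z:=gy_1$. Take $r,c_0,L_*$ from Lemma \ref{branching}, let $L_1\ge L_*$ be a constant to be chosen, and put
\begin{align*}
L:=\max\big\{L_1,\ (1-\epsilon)^{-1}\log(4C_1V)\big\}.
\end{align*}
Given $y_1$, the probability that $f_L(a_Lz)<1/(4V)$ is at most $1/4$, because $f_L$ is the $K$-invariant density of $ka_Lz$. So with probability at least $3/8$,
\begin{align*}
f_L(a_Lz)\ge\frac1{4V}\ge e^{-(1-\epsilon)L}f(z).
\end{align*}
By Lemma \ref{branching} and Fubini's theorem, there is a deterministic $t\in[c_0L/8,L]$ so that $(z,t)$ is $r$-branching with probability at least $c_0/8$.

Let $k\sim\eta_K$, $w:=ka_tg$ and $y_2:=wy_1$. Sample $(k',g')$ from the conditional law of $(k,g)$ given $(y_1,y_2)$, and put $w':=k'a_tg'$. Then $(y_1,w')$ has the same law as $(y_1,w)$, and $w'y_1=y_2$. Moreover $d(ko_\alpha,k'o_\alpha)\ge r$ with probability at least $c_0/16$.

\textbf{Step 2: prepending a path.} Let $w_0\sim\tau_{\alpha_1,L_0}*\dots*\tau_{\alpha_\ell,L_0}$ and $\xi_0\sim\nu$ be independent of each other and of everything above. The constant $L_0$ is chosen below. Put
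\begin{align*}
y_0:=w_0^{-1}y_1,\qquad\xi_1:=w_0\xi_0,\qquad\xi:=w\xi_1,\qquad\xi':=w'\xi_1.
\end{align*}
The point $y_0$ is uniform in $Z$ and independent of $(w_0,w,\xi_0)$. The flag $\xi_1$ has law $\nu$ and is independent of $(k,g,k',g')$.

Choose $R_1$ so that, with probability at least $c_0/32$, we have both $d(ko_\alpha,k'o_\alpha)\ge r$ and $|g|,|g'|\le R_1$. Given such values of $k,g,k',g'$, each of $g\xi_1$ and $g'\xi_1$ has law at most $e^{R_1}\nu$. Apply Lemma \ref{separation} with $e^{-R_1}/4$ in place of $\epsilon$, and take $L_1\ge8t_1/c_0$, so that $t\ge t_1$. We obtain $r'>0$ so that, with probability at least $c_0/64$,
\begin{align*}
d(\pi_\beta\xi,\pi_\beta\xi')\ge r'\qquad\text{for all }\beta\in\Delta.
\end{align*}
Let $L_0$ and $\delta$ be given by Proposition \ref{collapse} for the constants $c_0/64$ and $r'$.

\textbf{Step 3: a positive proportion of pairs.} Let $Z':=(K\backslash Z)\times Z$, where $G$ acts on the second factor only. Give $Z'$ the product of the normalized volume $dx$ and of $m$. Let $\mu$ be the law of $(Ky_0,y_0)$, which is $K$-invariant. Let $\tau$ be the law of $ww_0$, which is $L_0$-spread. The point $y:=(Ky_0,y_2)$ has a density $F$, with $\int F(x,\cdot)\,dm=1$ for almost every $x$. Both $(y,\xi)$ and $(y,\xi')$ have law $\tau*(\mu\otimes\nu)$.

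So Proposition \ref{collapse} applies, with $\xi^\beta:=\xi'$ for all $\beta$. The invariant vectors in $L^2(Z')$ are the functions of $x$, and the projection of $\sqrt F$ onto them has norm at least $\delta$.

Choose a constant $R_2$ so that $|gw_0|\le R_2$ with probability at least $1-\delta^2/4$. Put
\begin{align*}
\mathcal P:=\{(Kz,z'):z'\in Ka_tB_{R_2}z\}\subset Z',
\end{align*}
and let $\mathcal P_x$ be its fiber over $x$. The restriction of $\sqrt F$ to the complement of $\mathcal P$ has norm at most $\delta/2$. Hence, by the Cauchy--Schwarz inequality,
\begin{align*}
\frac{\delta^2}4\le\int\frac1V\Big(\int_{\mathcal P_x}\sqrt{F(x,z')}\,dm(z')\Big)^2dx\le\int\frac{m(\mathcal P_x)}V\,dx.
\end{align*}
Thus a proportion at least $\delta^2/4$ of the pairs $(z,z')\in Z^2$ satisfy $z'\in Ka_tB_{R_2}z$.

\textbf{Step 4: almost all pairs.} Apply (\ref{concentration}) to the action of $G\times G$ on $Z\times Z$. It shows that the pairs with $z'\notin B_sa_tB_{s+R_2}z$ form a proportion at most $Ce^{-cs}$. Finally, $t\le L\le(1+2\epsilon)\log(1+V)+C$. Renaming $\epsilon$ and $C$ concludes the proof.
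\end{proof}

\begin{proof}[Proof of Corollary \ref{lifting}]
Identify $\Omega$ with $\Lambda/\Gamma\subset G/\Gamma$, where $\Gamma$ is a point stabilizer. The covolume of $\Gamma$ is $V=m(G/\Lambda)\,\#\Omega$. Fix a bounded open neighborhood $\mathcal O$ of $e$ with $\mathcal O^{-1}\mathcal O\cap\Lambda=\{e\}$. The sets $\mathcal Ox$, for $x\in\Omega$, are disjoint, and they have equal measure, independent of $\Omega$. Note also that any element of $G$ which maps a point of $\Omega$ to a point of $\Omega$ belongs to $\Lambda$.

For (a), apply Corollary \ref{entropy}(b) to the sets $K\mathcal OS$ and $K\mathcal OS'$.

For (b), choose $\alpha$ with $\chi(H_\alpha)=1/\mathsf a$, and apply Theorem \ref{pairs} with $s=\epsilon'\log\#\Omega$. For all but a proportion $C(\#\Omega)^{-c\epsilon'}$ of the pairs $(x,x')$, the set $\mathcal Ox\times\mathcal Ox'$ contains a non-exceptional pair. For such $(x,x')$ there is $\gamma\in\Lambda\cap\mathcal O^{-1}B_sa_t^\alpha B_s\mathcal O$ with $\gamma x=x'$, and
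\begin{align*}
\log\|\gamma\|\le t/\mathsf a+C(s+1).
\end{align*}
Taking $\epsilon'$ and the parameter $\epsilon$ of Theorem \ref{pairs} small enough gives the claim when $\#\Omega$ is large. The remaining values of $\#\Omega$ are covered by enlarging $C$.
\end{proof}

\begin{thebibliography}{GMSY}
\bibitem[AB]{AB} E. Assing and V. Blomer, \emph{The density conjecture for principal congruence subgroups}, Duke Math. J. 173 (2024).
\bibitem[ABN]{ABN} E. Assing, V. Blomer and P. Nelson, \emph{Local analysis of the Kuznetsov formula and the density conjecture}, preprint, 2024.
\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.
\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.
\bibitem[Bor]{Bor} A. Borel, \emph{Density properties for certain subgroups of semi-simple groups without compact components}, Ann. of Math. 72 (1960).
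\bibitem[Cor]{Cor} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. 102 (1990).
\bibitem[Del]{Del} T. Delzant, \emph{Sous-groupes distingu\'es et quotients des groupes hyperboliques}, Duke Math. J. 83 (1996).
\bibitem[EK]{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).
\bibitem[FG]{FG} M. Fr\k{a}czyk and T. Gelander, \emph{Infinite volume and infinite injectivity radius}, Ann. of Math. 197 (2023).
\bibitem[FL]{FL} M. Fr\k{a}czyk and M. Lee, \emph{Discrete subgroups with finite Bowen--Margulis--Sullivan measure in higher rank}, arXiv:2305.00610.
\bibitem[FO]{FO} M. Fr\k{a}czyk and H. Oh, \emph{Zariski-dense non-tempered subgroups in higher rank of nearly optimal growth}, arXiv:2410.19551.
\bibitem[Fur]{Fur} H. Furstenberg, \emph{A Poisson formula for semi-simple Lie groups}, Ann. of Math. 77 (1963).
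\bibitem[GMSY]{GMSY} I. Gekhtman, S. Machado, O. Solan and Y. Yifrach, \emph{Applications of almost stationarity I: quantitative growth of injectivity radius and Stuck--Zimmer theorem}, arXiv:2608.01382, and \emph{The structure of almost stationary measures}, arXiv:2608.01466.
\bibitem[GLM]{GLM} T. Gelander, A. Levit and G. Margulis, \emph{Effective discreteness radius of stabilizers for stationary actions}, Michigan Math. J. 72 (2022).
\bibitem[GK]{GK} K. Golubev and A. Kamber, \emph{On Sarnak's density conjecture and its applications}, Forum Math. Sigma 11 (2023).
\bibitem[GS]{GS} G. Greschonig and K. Schmidt, \emph{Ergodic decomposition of quasi-invariant probability measures}, Colloq. Math. 84/85 (2000).
\bibitem[JK]{JK} S. Jana and A. Kamber, \emph{On the local $L^2$-bound of the Eisenstein series}, Forum Math. Sigma 12 (2024).
\bibitem[KL]{KL} A. Kamber and H. Lavner, \emph{Optimal lifting for the projective action of $\mathrm{SL}_3(\mathbb Z)$}, Algebra Number Theory 17 (2023).
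\bibitem[Leu]{Leu} E. Leuzinger, \emph{Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces}, Comment. Math. Helv. 78 (2003).
\bibitem[NZ]{NZ} A. Nevo and R. Zimmer, \emph{A structure theorem for actions of semisimple Lie groups}, Ann. of Math. 156 (2002).
\bibitem[Q]{Q} J.-F. Quint, \emph{Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini}, Travaux Math. 14 (2003).
\bibitem[Sam]{Sam} A. Sambusetti, \emph{Asymptotic properties of coverings in negative curvature}, Geom. Topol. 12 (2008).
\bibitem[Sar]{Sar} P. Sarnak, \emph{Letter to S. Miller and N. Talebizadeh Sardari on optimal strong approximation by integral points on quadrics}, 2015.
\bibitem[Sk]{Sk} A. Skenderi, \emph{Zariski density of discrete subgroups via critical exponents and unitary representations}, arXiv:2608.04966.
\end{thebibliography}

\end{document}
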